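\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newcommand{\C}{\mathbb C}
\newcommand{\co}{\mathcal O}
\newcommand{\cf}{\mathcal F}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}
\title{Universality of Bergman spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For $2<p<\infty$, a Banach space is shown to be isomorphic to a complemented subspace of the Bergman space $A^p$ of some bounded pseudoconvex domain exactly when it embeds in $\ell^p$. The domain can be taken in $\C^3$. In particular there are Bergman spaces without the approximation property, hence without a basis. A smoothly bounded pseudoconvex domain in $\C^3$ is also constructed on which $H^\infty$ fails the approximation property.
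\end{abstract}
\maketitle

\section*{Introduction}

For a domain $\Omega\subset\C^n$ and $1<p\le\infty$, write $A^p(\Omega)$ for the space of holomorphic functions in $L^p(\Omega)$. Thus $A^\infty(\Omega)=H^\infty(\Omega)$. Chakrabarti, Edholm and McNeal \cite{CEM} organized the study of these spaces around three problems:
\begin{description}
\item[\rm(Q1)] describe the dual of $A^p(\Omega)$;
\item[\rm(Q2)] approximate its elements in norm by better behaved functions;
\item[\rm(Q3)] produce elements of $A^p(\Omega)$ from $L^p$ data.
\end{description}
They showed that the expected answers fail on the Hartogs triangle, and recovered positive results from substitute projections and from partial sums of Laurent series. Whether such operators exist on a given domain is a question about the Banach space $A^p(\Omega)$.

One general restriction is known: for $p<\infty$, the space $A^p(\Omega)$ embeds in $\ell^p$ \cite{KW}. The main result says that for $p>2$ its complemented subspaces obey no other restriction, even on pseudoconvex domains. Write $X\prec Y$ if $X$ is isomorphic to a complemented subspace of $Y$.

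\begin{theorem}\label{T:main}
Let $2<p<\infty$. For a Banach space $X$, the following are equivalent:
\begin{itemize}
\item[(i)] $X$ is isomorphic to a closed subspace of $\ell^p$;
\item[(ii)] $X\prec A^p(\Omega)$ for some domain $\Omega$, in some $\C^n$;
\item[(iii)] $X\prec A^p(\Omega)$ for some bounded pseudoconvex domain $\Omega\subset\C^3$.
\end{itemize}
For $p=\infty$, (iii) holds whenever $X$ is the dual of a separable Banach space.
\end{theorem}

Without pseudoconvexity, the remaining exponents are covered too.

\begin{theorem}\label{T:small}
If $1<p\le2$ and $X$ is a closed subspace of $\ell^p$, then $X\prec A^p(\Omega)$ for some bounded domain $\Omega\subset\C^3$.
\end{theorem}

A finite-dimensional version holds on a single smooth domain.

\begin{theorem}\label{T:smooth}
Let $2<p\le\infty$. There is a bounded pseudoconvex domain $\Omega\subset\C^3$ with $C^\infty$ boundary such that
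$\big(\bigoplus_kE_k\big)_{\ell^p}\prec A^p(\Omega)$
for every sequence of finite-dimensional subspaces $E_k\subset\ell^p$.
\end{theorem}

These theorems bear on all three problems. For $2<p<\infty$, with conjugate exponent $q$:
\begin{itemize}
\item[(a)] every quotient of $\ell^q$ is complemented in the dual of $A^p$ of a bounded pseudoconvex domain;
\item[(b)] on some such domain, no sequence of compact operators on $A^p$ converges strongly to the identity, so $A^p$ has no basis;
\item[(c)] on a smoothly bounded one, $(A^p)'$ is not isomorphic to any weighted Bergman space of exponent $q$, and there is no bounded projection of $L^p$ onto $A^p$.
\end{itemize}
Also, $H^\infty$ of a smoothly bounded pseudoconvex domain can fail the approximation property.

Earlier results point the other way. On the disc $A^p\cong\ell^p$ for $p<\infty$ \cite{LP}, and for radial weights there the weighted spaces of bounded holomorphic functions have only two isomorphism types \cite{Lus}. On bounded Reinhardt domains, square partial sums of Laurent series converge in $A^p$ for $1<p<\infty$ \cite{CEM}. On monomial polyhedra, $A^p$ is complemented in $L^p$ and its dual is a weighted Bergman space \cite{CE}. The closest predecessor of Theorem \ref{T:main} is Milne's theorem that every Banach space is complemented in a uniform algebra \cite{Mil}; his algebra lives on the unit ball of the dual space. I know of no earlier domain in $\C^n$ on which $A^p$ or $H^\infty$ was shown to fail the approximation property.

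The proof encodes the equations of $X$ in a grid of complex lines, with one line for each unknown and one for each equation, as in the Tanner graph of a code \cite{Tan}. Liouville's theorem and the residue theorem enforce the equations. The growth conditions this requires are obtained from a plurisubharmonic weight whose poles force functions to vanish. This is where $p>2$ enters. The use of such poles, and the insertion of small copies of a bad weight into a smooth domain, come from the counterexamples to $\bar\partial$ estimates in \cite{Sib,Ber,FS}. Recent examples of related behavior for $p>2$ are in \cite{BGN,Du}.

The theorems produce complemented copies of $X$; they do not identify all of $A^p(\Omega)$. Domains in $\C^2$, and pseudoconvex domains when $1<p<2$, are not settled here.

Section \ref{S:break} derives the consequences above. Section \ref{S:general} treats arbitrary domains, and Section \ref{S:weights} contains the main construction. Theorems \ref{T:main} and \ref{T:small} are proved in Section \ref{S:circular}, and Theorem \ref{T:smooth} in Section \ref{S:smooth}.

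\section{Breakdown on pseudoconvex domains}\label{S:break}

This section combines the theorems of the Introduction with classical examples from Banach space theory. Nothing in it is used later.

\subsection{Failure of representation}

\begin{corollary}
Let $2<p<\infty$ and let $q$ be conjugate to $p$.
\begin{itemize}
\item[(i)] $Y\prec A^p(\Omega)'$ for some bounded pseudoconvex $\Omega$ if and only if $Y$ is isomorphic to a quotient of $\ell^q$.
\item[(ii)] On the domain of Theorem \ref{T:smooth}, $A^p(\Omega)'$ embeds in no space $L^q(\mu)$. Moreover $A^p(\Omega)$ has no unconditional basis and is not complemented in $L^p(\Omega)$.
\end{itemize}
\end{corollary}

\begin{proof}
Part (i) is the dual of Theorem \ref{T:main}, since all the spaces are reflexive.

For (ii), recall that a space has the Gordon--Lewis property if every $1$-summing operator from it to $\ell^2$ factors through an $L^1$ space. This property is self-dual and passes to complemented subspaces. It holds for spaces with an unconditional basis, and for subspaces of $L^1$, hence for separable subspaces of $L^q(\mu)$. See \cite[Ch.~17]{DJT} and \cite[Ch.~8]{Pis}. Since $p>2$, there are finite-dimensional $E_k\subset\ell^p$ with unbounded Gordon--Lewis constants \cite{FJ}. By Theorem \ref{T:smooth}, $A^p(\Omega)$ fails the property. This gives the first two assertions. The adjoint of a bounded projection onto $A^p(\Omega)$ would embed $A^p(\Omega)'$ in $L^q(\Omega)$.
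\end{proof}

\subsection{Failure of approximation}

A Banach space has the \emph{approximation property} if its identity is a limit of finite rank operators, uniformly on compact sets. Allowing compact operators defines the weaker \emph{compact approximation property}. Both pass to complemented subspaces.

\begin{corollary}
\begin{itemize}
\item[(i)] For $2<p<\infty$ there is a bounded pseudoconvex $\Omega\subset\C^3$ such that $A^p(\Omega)$ fails the compact approximation property. In particular it has no Schauder basis. For $r>p$, there is no sequence of bounded linear maps $T_k:A^p(\Omega)\to A^r(\Omega)$ with $\|T_kf-f\|_p\to0$ for all $f$.
\item[(ii)] On the smooth domain of Theorem \ref{T:smooth} with $p=\infty$, one has $Y'\prec H^\infty(\Omega)$ for every separable $Y$. Hence $H^\infty(\Omega)$ fails the approximation property.
\end{itemize}
\end{corollary}

\begin{proof}
For $p>2$, $\ell^p$ has a subspace without the compact approximation property \cite{Dav,Cas}. Apply Theorem \ref{T:main} to it. The inclusion $A^r(\Omega)\subset A^p(\Omega)$ is compact, by Montel's theorem and H\"older's inequality. This proves (i).

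Let $(E_k)$ be dense among the finite-dimensional spaces in the Banach--Mazur distance. Johnson \cite{Joh} proved that $Y'\prec(\bigoplus E_k)_{\ell^\infty}$ for every separable $Y$. Each $E_k$ is isometric to a subspace of $\ell^\infty$, so Theorem \ref{T:smooth} applies. Finally, the subspace used in (i) is the dual of a separable space.
\end{proof}

\section{General domains}\label{S:general}

\subsection{Notation}

Scalars are complex. Points of $\C^2$ are written $x=(z,y)$, and elements of $\ell^p$ are written $\xi=(\xi_i)_{i\ge1}$. The exponent conjugate to $p$ is $q$, and $1/\infty=0$. The volume of a set $N$ is $|N|$. Plurisubharmonic is abbreviated psh. For a function $\Psi$ on $\C^2$, put
\[
\cf^p_\Psi=\{g\in\co(\C^2):\ ge^{-\Psi}\in L^p(\C^2)\},
\]
normed by $\|ge^{-\Psi}\|_p$. To prove $X\prec Y$, it suffices to find bounded linear maps $J:X\to Y$ and $R:Y\to X$ with $RJ=I$.

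\subsection{Discretization}

The following fact is in \cite{KW}. It gives (ii)$\Rightarrow$(i) in Theorem \ref{T:main}.

\begin{proposition}\label{P:embed}
For $1<p<\infty$ and any domain $\Omega$, the space $A^p(\Omega)$ is isomorphic to a closed subspace of $\ell^p$.
\end{proposition}

\begin{proof}
The unit ball of $A^p(\Omega)$ is equicontinuous on compact sets. Subdividing the cubes of a Whitney decomposition therefore gives a partition into cubes $Q_i$, with centers $x_i$, such that
$\|f-\sum_if(x_i)\mathbf 1_{Q_i}\|_p\le\frac12\|f\|_p$ for all $f\in A^p(\Omega)$. The embedding is $f\mapsto(|Q_i|^{1/p}f(x_i))_i$.
\end{proof}

\section{Weighted spaces of entire functions}\label{S:weights}

Throughout this section $1<p\le\infty$ and $X$ is a closed subspace of $\ell^p$, weak-$*$ closed if $p=\infty$.

\subsection{A grid of lines}

Replace $X$ by its isometric image under $\xi\mapsto2^{-1/p}(\xi_1,\xi_1,\xi_2,\xi_2,\dots)$. Then $X$ contains no coordinate vector. So in the annihilator $X^\perp\subset\ell^q$, each set $\{\lambda:\lambda_i\neq0\}$ is open and dense. By Baire's theorem there is a dense sequence $\lambda^1,\lambda^2,\dots$ in $X^\perp$ with all coordinates nonzero. Thus
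\begin{equation}\label{E:equations}
X=\Big\{\xi\in\ell^p:\ \sum_i\lambda^j_i\xi_i=0\ \text{ for all }j\Big\},\qquad\lambda^j_i\neq0.
\end{equation}
Define
\[
b_i=4^i,\qquad S(z)=\prod_{i\ge1}(1-z/b_i),\qquad F(z,y)=S(z)S(y).
\]
The set $\Gamma=\{F=0\}$ is the union of the lines $\{z=b_i\}$ and $\{y=b_j\}$. Its \emph{nodes} are the points $(b_i,b_j)$. The following subsets of $\Gamma$ will be called \emph{test sets}:
\[
P_i=(b_i,0),\qquad V_{ik}=\{z=b_i,\ |y|=2\cdot4^k\},\qquad H_{jk}=\{|z|=3\cdot4^k,\ y=b_j\},
\]
where $i,j,k\ge1$. On them $|x|^2$ equals $16^i$, $16^i+4\cdot16^k$ and $16^j+9\cdot16^k$. Expansion in base $16$ shows that different test sets lie on different spheres. Each ball meets only finitely many of them.

\begin{proposition}\label{P:grid}
There are distinct test sets $K_1,K_2,\dots$, including all the $P_i$, weights $w_\nu=|e^{g_\nu}|$ with $g_\nu\in\co(\C^2)$, and a linear map $T:X\to\co(\C^2)$, with the following properties.
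\begin{itemize}
\item[(i)] $T\xi(P_i)=\xi_i$, and $\{T\xi:\|\xi\|\le1\}$ is locally uniformly bounded.
\item[(ii)] The numbers $\alpha_\nu(\xi)=\max_{K_\nu}w_\nu|T\xi|$ satisfy $\|(\alpha_\nu(\xi))_\nu\|_{\ell^p}\le6\|\xi\|$.
\item[(iii)] Let $h:\Gamma\to\C$ be entire on each line, and let $m_\nu(h)$ be the mean of $w_\nu|h|$ over $K_\nu$. If $(m_\nu(h))_\nu\in\ell^p$, then $(h(P_i))_i$ belongs to $X$ and has norm at most $\|(m_\nu(h))_\nu\|_{\ell^p}$.
\end{itemize}
\end{proposition}

\begin{proof}
\emph{The map $T$.} By interpolating logarithms, choose zero-free entire functions $h_i$ of one variable with $h_i(0)=1$ and $h_i(b_j)=S'(b_i)\lambda^j_i$ for all $j$. For $\xi\in X$ put
\[
G_j(z)=S(z)\sum_i\frac{\lambda_i^j\xi_i}{z-b_i}.
\]
This is entire, and $G_j(b_i)=\xi_ih_i(b_j)$. The functions
\[
e_{i,n}(z)=\frac{S(z)\,(z/b_i)^n}{S'(b_i)(z-b_i)}
\]
satisfy $e_{i,n}(b_k)=\delta_{ik}$, and tend to $0$ uniformly on $|z|\le b_i/2$ as $n\to\infty$. Set
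\begin{align*}
T_1\xi(z,y)&=\sum_i\xi_ih_i(y)\,e_{i,n_i}(z),\\
T\xi(z,y)&=T_1\xi(z,y)+\sum_j\big(G_j(z)-T_1\xi(z,b_j)\big)\,e_{j,n_j'}(y).
\end{align*}
Choose the $n_i$, and then the $n'_j$, so large that the $k$th term of each series is at most $2^{-k}\|\xi\|$ on $\{|z|,|y|\le b_k/2\}$ for all $\xi\in X$. The factor $G_j(z)-T_1\xi(z,b_j)$ vanishes at every $b_i$. Hence
\begin{equation}\label{E:lines}
T\xi(b_i,y)=\xi_ih_i(y),\qquad T\xi(z,b_j)=G_j(z),
\end{equation}
and (i) holds.

\emph{The weights.} Give each $P_i$ the weight $1$. Give each $V_{ik}$ the weight $w=2^{-i-k}/|h_i(y)|$. By \eqref{E:lines}, $w|T\xi|\le2^{-i-k}\|\xi\|$ there.

For $\xi\in X$, equation \eqref{E:equations} gives
\[
\frac{zG_j(z)}{S(z)}=\sum_i\lambda^j_i\xi_i\,\frac{b_i}{z-b_i}.
\]
On $|z|=3\cdot4^k$ the factors $b_i/(z-b_i)$ are bounded by $4$, and each tends to $0$ as $k\to\infty$. Since $q<\infty$, H\"older's inequality and dominated convergence give $|zG_j/S|\le\eta_{jk}\|\xi\|$ on this circle, where $\eta_{jk}\to0$ as $k\to\infty$. Choose $k(j,1)<k(j,2)<\cdots$ with $\eta_{j,k(j,l)}\le4^{-j-l}$. Give $H_{j,k(j,l)}$ the weight $w=2^l|z/S(z)|$, and discard the other $H_{jk}$. Then $w|T\xi|\le2^{-j-l}\|\xi\|$ on $H_{j,k(j,l)}$.

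Summing the three types gives (ii) with constant $3$. Real parts of holomorphic polynomials are dense in the real continuous functions on a circle. So each weight on a circle can be replaced, within a factor $2$, by one of the form $|e^g|$ with $g$ a polynomial. This gives (ii) as stated.

\emph{Proof of (iii).} Put $\xi_i=h(P_i)$. Since $P_i$ has weight $1$, the norm bound holds. The mean of $|h(b_i,y)/h_i(y)|$ over $|y|=2\cdot4^k$ is $O(2^k)$. By Cauchy's estimates this entire function is constant. Hence $h(b_i,b_j)=\xi_iS'(b_i)\lambda^j_i$. For $k=k(j,l)$, the residue theorem gives
\[
\Big|\sum_{i\le k}\lambda_i^j\xi_i\Big|=\Big|\frac1{2\pi i}\int_{|z|=3\cdot4^k}\frac{h(z,b_j)}{S(z)}\,dz\Big|\le2^{1-l}\sup_\nu m_\nu(h).
\]
Letting $l\to\infty$ shows that $\xi$ satisfies \eqref{E:equations}.
\end{proof}

\subsection{Concentrating a weight on the test sets}

The next step builds a weight that is concentrated on the $K_\nu$ and is a power of $|B|e^{-\theta}$, with $B$ entire and $\theta$ psh.

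\begin{proposition}\label{P:peak}
Let $0<b\le1$, and let $V$ be a function on $\C^2$ that is locally bounded above. There are an entire function $B$, a continuous psh function $\theta$, a continuous function $W>0$, and disjoint open neighborhoods $N_\nu$ of the $K_\nu$, such that $\omega=(|B|e^{-\theta})^b$ satisfies the following.
\begin{itemize}
\item[(i)] $\omega\le W$, and $\|W\,T\xi\|_p\le C\|\xi\|$ for $\xi\in X$.
\item[(ii)] $m_\nu(h)\le C\|\omega h\|_{L^p(N_\nu)}$ for $h\in\co(N_\nu)$.
\item[(iii)] On each $N_\nu$, $B\ne0$ and $(1-b)\log|B|+b\theta\ge V$.
\item[(iv)] $B$ is nonzero at the nodes, and has only simple zeros on each line of $\Gamma$.
\end{itemize}
The constant $C$ depends only on $p$ and $b$.
\end{proposition}

\begin{proof}
Let $\rho_\nu$ be the value of $|x|^2$ on $K_\nu$. Renumber so that $\rho_\nu$ increases, and choose $0<\tau_1<\rho_1<\tau_2<\rho_2<\cdots$. Write $d_\nu=\operatorname{dist}(\cdot,K_\nu)$.

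\emph{Peak functions.} Suppose $K_\nu=\{z=a,\ |y|=r\}$. For $M>0$ such that $2Mr^2$ is an integer, put
\[
k_\nu(z,y)=e^{2Ma(z-a)}(y/r)^{2Mr^2}.
\]
For a circle $H_{jk}$ exchange the variables, and for a point $(a,0)$ omit the second factor. Then
\begin{equation}\label{E:peak}
|k_\nu|\,e^{-M(|x|^2-\rho_\nu)}=e^{-MQ_\nu},
\end{equation}
where $Q_\nu\ge d_\nu^2$ everywhere and $Q_\nu\le5d_\nu^2$ if $d_\nu\le1$. Indeed, for a point $Q_\nu=d_\nu^2$. For the circle above,
\[
Q_\nu=|z-a|^2+r^2(s^2-1-2\log s),\qquad s=|y|/r,
\]
and the bounds follow from $1-1/s\le\log s\le s-1$.

\emph{Tolerances.} Choose a continuous $\Lambda\ge1$ with $|T\xi|\le\Lambda\|\xi\|$. By Proposition \ref{P:grid}(i), the functions $T\xi$ with $\|\xi\|\le1$ are locally equicontinuous. So $K_\nu$ has a neighborhood $U_\nu\subset\{d_\nu<1\}$, relatively compact in the shell $\tau_\nu<|x|^2<\tau_{\nu+1}$, on which
\begin{equation}\label{E:equi}
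w_\nu|T\xi|\le\alpha_\nu(\xi)+2^{-\nu}\|\xi\|.
\end{equation}
Put $U_0=\emptyset$. Choose a continuous $\epsilon>0$ on $\C^2$ with
\begin{equation}\label{E:tol}
\|\epsilon\Lambda\|_p\le1,\qquad 2\epsilon\le2^{-1/b}e^{-5}w_\nu\ \text{ on each }U_\nu.
\end{equation}

\emph{The functions $\theta$ and $B$.} Numbers $M_1<M_2<\cdots$ are chosen below. Let $\chi$ be the convex function that vanishes on $[0,\tau_1]$ and has slope $M_\nu$ on $[\tau_\nu,\tau_{\nu+1}]$. Put
\[
\theta=\chi(|x|^2),\qquad N_\nu=\{d_\nu<M_\nu^{-1/2}\}.
\]
Let $B_0$ be a constant with $0<|B_0|\le1$. For $\nu\ge1$ take $M=M_\nu$ in $k_\nu$, and define
\[
B_\nu=|N_\nu|^{-1/(bp)}\,e^{g_\nu/b}\,e^{\chi(\rho_\nu)}\,k_\nu .
\]
Put $u_\nu=(|B_\nu|e^{-\theta})^b$ for $\nu\ge0$. The graph of $\chi$ lies above its tangent line at $\rho_\nu$. So \eqref{E:peak} gives, for $\nu\ge1$,
\begin{equation}\label{E:u}
u_\nu\le|N_\nu|^{-1/p}\,w_\nu\,e^{-bM_\nu Q_\nu},\quad\text{with equality on }U_\nu .
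\end{equation}

Choose $M_\nu$ inductively, so large that:
\begin{enumerate}
\item $N_\nu\subset U_\nu$ and $|N_\nu|\le1$;
\item $u_\nu\le2^{-\nu}\epsilon$ on $\{|x|^2\le\tau_{\nu+2}\}\setminus U_\nu$;
\item $u_\mu\le2^{-\mu}\epsilon$ on $\{\tau_{\nu+1}\le|x|^2\le\tau_{\nu+2}\}$ for $0\le\mu<\nu$;
\item $\theta+\frac{1-b}b\log(\frac12e^{-5}w_\nu)\ge V$ on $U_\nu$.
\end{enumerate}
Condition (2) can be met by \eqref{E:u}, because $|N_\nu|^{-1}$ grows polynomially in $M_\nu$. Conditions (3) and (4) can be met because the earlier $B_\mu$ are fixed (or bounded by $1$, for $\mu=0$), while $\theta\ge M_\nu(|x|^2-\tau_\nu)$. None of these estimates depends on the later slopes. For all sufficiently small $B_0$ we also have $u_0\le\epsilon$ on $\{|x|^2\le\tau_2\}$. Therefore
\begin{equation}\label{E:tail}
u_\nu\le2^{-\nu}\epsilon\quad\text{on }\C^2\setminus U_\nu,\qquad\nu\ge0.
\end{equation}
Thus $B=\sum_{\nu\ge0}B_\nu$ and $W=\sum_{\nu\ge0}u_\nu$ converge locally uniformly. An entire function of one variable has countably many critical values, and there are countably many lines and nodes. So (iv) holds once $B_0$ avoids a countable set.

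\emph{Upper bound.} Since $b\le1$, we have $\omega\le W$. For $s\le1$, the volume of $\{d_\nu<s\}$ is a constant times $s^4$ for a point, and a constant times $rs^3$ for a circle of radius $r$. Hence
$\|e^{-bM_\nu d_\nu^2}\|_{L^p(U_\nu)}\le C|N_\nu|^{1/p}$. By \eqref{E:equi} and \eqref{E:u},
\[
\|u_\nu T\xi\|_{L^p(U_\nu)}\le C\big(\alpha_\nu(\xi)+2^{-\nu}\|\xi\|\big).
\]
By \eqref{E:tail}, $W\le2\epsilon+\sum_\nu u_\nu\mathbf 1_{U_\nu}$. The $U_\nu$ are disjoint, so (i) follows from \eqref{E:tol} and Proposition \ref{P:grid}(ii).

\emph{Lower bound.} On $N_\nu$, \eqref{E:u} gives $u_\nu\ge e^{-5}|N_\nu|^{-1/p}w_\nu\ge e^{-5}w_\nu$. There, by \eqref{E:tail} and \eqref{E:tol},
\[
\sum_{\mu\ne\nu}u_\mu^{1/b}\le(2\epsilon)^{1/b}\le\tfrac12u_\nu^{1/b}.
\]
So $|B|\ge\frac12|B_\nu|$ on $N_\nu$, and
\begin{equation}\label{E:lower}
\omega\ge\tfrac12e^{-5}|N_\nu|^{-1/p}w_\nu\quad\text{on }N_\nu .
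\end{equation}
Since $(1-b)\log|B|+b\theta=\theta+\frac{1-b}b\log\omega$, conditions (1) and (4) give (iii).

Finally, apply the sub-mean value inequality to $|he^{g_\nu}|$ on the balls of radius $M_\nu^{-1/2}$ centered on $K_\nu$, and average over the centers. This gives
\[
m_\nu(h)\le\frac C{|N_\nu|}\int_{N_\nu}w_\nu|h|\le C|N_\nu|^{-1/p}\|w_\nu h\|_{L^p(N_\nu)}.
\]
With \eqref{E:lower}, this proves (ii).
\end{proof}

\subsection{A plurisubharmonic weight}

The weight $\omega$ need not have the form $e^{-\Psi}$ with $\Psi$ psh, but $\omega/|B|$ does. When $p>2$, functions integrable against the latter weight are forced to be divisible by $B$ along $\Gamma$.

\begin{proposition}\label{P:psh}
Let $2<p\le\infty$ and $\gamma=1+6/p$. There are an integer $m\ge1$ and a psh function $\Psi$ on $\C^2$ with the following properties.
\begin{itemize}
\item[(i)] On $\C^2\setminus\Gamma$, the function $\Psi-m\log|F|$ is continuous, psh, and at least $\gamma\log(1+|x|)$.
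\item[(ii)] There are linear maps $J:X\to\cf^p_\Psi$ and $R:\cf_\Psi^p\to X$ with $RJ=I$, whose norms are bounded in terms of $p$ alone. The map $R$ has the form $Rg=(c_i\,g(P_i))_i$.
\end{itemize}
\end{proposition}

\begin{proof}
Since $p>2$, we can fix $b\in(0,1)$ and $m$, depending only on $p$, with
\begin{equation}\label{E:sigma}
\sigma:=\frac2{1-b}+\frac2m\le p.
\end{equation}
Apply Proposition \ref{P:peak} with $V=m\log|F|+\gamma\log(1+|x|)$, and put
\[
\Psi=\max\big\{(1-b)\log|B|+b\theta,\ V\big\}.
\]
This is psh and satisfies (i). Also $|B|e^{-\Psi}\le\omega$ almost everywhere, with equality on each $N_\nu$.

Define $J\xi=B\cdot T\xi$. It is bounded by Proposition \ref{P:peak}(i).

Now let $g\in\cf^p_\Psi$, and let $a\in\Gamma$ be a zero of $B$. By Proposition \ref{P:peak}(iv), $(B,F)$ is a coordinate system at $a$. Near $a$ we have $e^{-\Psi}\ge c/\kappa$ with $c>0$, where $\kappa=\max\{|B|^{1-b},|F|^m\}$. The set $\{\kappa<s\}$ has volume comparable to $s^\sigma$ near $a$. By \eqref{E:sigma}, $1/\kappa$ is not in $L^p$ of any neighborhood of $a$. Hence $g(a)=0$.

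It follows that $h=g/B$ defines a function on $\Gamma$ that is entire on each line. It is also holomorphic on each $N_\nu$, where $\omega|h|=|g|e^{-\Psi}$. The $N_\nu$ are disjoint, so Proposition \ref{P:peak}(ii) gives
\[
\|(m_\nu(h))_\nu\|_{\ell^p}\le C\|ge^{-\Psi}\|_p.
\]
By Proposition \ref{P:grid}(iii), $Rg=(g(P_i)/B(P_i))_i$ is a bounded map into $X$. Since $T\xi(P_i)=\xi_i$, we have $RJ=I$.
\end{proof}

\section{Circular domains}\label{S:circular}

The weighted spaces are now realized on bounded domains. The map
\[
\pi:\C^2\times\C^*\to\C^3,\qquad\pi(x,t)=(tx,t),
\]
is biholomorphic onto its image and has real Jacobian $|t|^4$. It sends the set where $|t|(1+|x|)<1$ into the unit ball.

Both domains below have the form $\Omega=\pi(\Omega_0)$, where the fibers of $\Omega_0$ over $x$ are punctured discs or annuli centered at $0$. For an integer $k$, the operator
\[
\Pi_kf(\zeta)=\frac1{2\pi}\int_0^{2\pi}e^{-ik\vartheta}f(e^{i\vartheta}\zeta)\,d\vartheta
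\]
is a contractive projection on $A^p(\Omega)$. Its range consists of the $f\in A^p(\Omega)$ for which $f\circ\pi=t^kf_k(x)$, with $f_k$ holomorphic on the base of $\Omega_0$.

\subsection{Proof of Theorem \ref{T:main}}

The implication (iii)$\Rightarrow$(ii) is trivial, and (ii)$\Rightarrow$(i) is Proposition \ref{P:embed}. A separable space is a quotient of $\ell^1$, so its dual is isometric to a weak-$*$ closed subspace of $\ell^\infty$. It therefore remains to prove (iii) for $X$ as in Section \ref{S:weights}, with $2<p\le\infty$.

With $\Psi$, $m$, $\gamma$ from Proposition \ref{P:psh}, put
\[
\Phi=\frac{\Psi-m\log|F|}{\gamma},\qquad
\Omega_0=\{(x,t):\ x\in\C^2\setminus\Gamma,\ 0<|t|<e^{-\Phi(x)}\}.
\]
The base $\C^2\setminus\Gamma$ is connected and pseudoconvex, and $\Phi$ is continuous and psh on it. So $\Omega=\pi(\Omega_0)$ is a pseudoconvex domain. It is bounded because $\Phi\ge\log(1+|x|)$.

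Suppose $f\circ\pi=tf_1(x)$. Integrating in $t$, or taking the supremum if $p=\infty$, gives
\[
\|f\|_{L^p(\Omega)}=c_p\|f_1e^{-\gamma\Phi}\|_p=c_p\|F^mf_1\,e^{-\Psi}\|_p .
\]
Since $\Psi$ is locally bounded above, finiteness of this norm makes $F^mf_1$ locally square integrable in $\C^2$. It then extends holomorphically across $\Gamma$. Thus $f\mapsto c_pF^mf_1$ is an isometry of the range of $\Pi_1$ onto $\cf^p_\Psi$. Hence $X\prec\cf^p_\Psi\prec A^p(\Omega)$. \qed

\subsection{Proof of Theorem \ref{T:small}}

Apply Proposition \ref{P:peak} with $b=1$ and $V=0$, and put $\psi=-\log W$. By parts (i) and (ii) of that proposition, and Proposition \ref{P:grid}, the maps $T$ and $h\mapsto(h(P_i))_i$ show that $X\prec\cf^p_\psi$.

Since $7p>6$, the integral $\int_r^{2r}\rho^{5-7p}d\rho$ tends to infinity as $r\to0$. So there are continuous functions $r_1,r_2$ on $\C^2$ with
\[
0<r_1<r_2\le\frac1{1+|x|},\qquad2\pi\int_{r_1(x)}^{r_2(x)}\rho^{5-7p}\,d\rho=W(x)^p.
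\]
Let $\Omega_0=\{r_1(x)<|t|<r_2(x)\}$. Then $\Omega=\pi(\Omega_0)$ is a bounded domain, and the range of $\Pi_{-7}$ is isometric to $\cf^p_\psi$. \qed

\section{Smoothly bounded Hartogs domains}\label{S:smooth}

Throughout this section $2<p\le\infty$, and $C$ denotes constants depending only on $p$.

\subsection{Smooth weights}

\begin{lemma}\label{L:finite}
Let $E\subset\ell^p$ be finite-dimensional. There are $M>0$, a real function $h\in C_c^\infty(\C^2)$ with $|x|^2+h$ psh, a linear map $J$ from $E$ to the polynomials, and a linear combination $R$ of point evaluations with coefficients in $E$, such that $RJ=I$ and
\[
\|(J\xi)\,e^{-M(|x|^2+h)}\|_p\le C\|\xi\|,\qquad
\|Rg\|\le C\|g\,e^{-M(|x|^2+h)}\|_{L^p(D)}.
\]
The second bound holds for every sufficiently large ball $D$ centered at $0$ and every $g\in\co(D)$.
\end{lemma}

\begin{proof}
Let $\Psi,J_0,R_0$ be given by Proposition \ref{P:psh} for $X=E$. An element of $E$ is determined linearly by finitely many of its coordinates. So $R_0$ agrees on $\cf^p_\Psi$ with a finite combination $R$ of point evaluations, with coefficients in $E$.

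Let $\Psi_j$ be smooth psh functions decreasing to $\Psi$. For large $j$,
\begin{equation}\label{E:local}
\|Rg\|\le(\|R_0\|+1)\,\|ge^{-\Psi_j}\|_{L^p(|x|<j)}
\end{equation}
for all $g$ holomorphic on $\{|x|<j\}$. Otherwise, normalize a sequence of counterexamples to have norm $1$. They are locally bounded, so a subsequence converges locally uniformly. By Fatou's lemma the limit $g$ lies in the unit ball of $\cf^p_\Psi$, and yet $\|R_0g\|\ge\|R_0\|+1$.

Fix such a $j$. Let $J_1\xi$ be a Taylor polynomial of $J_0\xi$ of high fixed degree. Then $RJ_1$ is close to the identity of $E$. Since $\Psi_j\ge\Psi$, the map $J=J_1(RJ_1)^{-1}$ satisfies
\[
\|(J\xi)e^{-\Psi_j}\|_{L^p(|x|<j+2)}\le C\|\xi\|.
\]

On $\{|x|\le j+2\}$, let $\Psi'$ be the regularized maximum of $\Psi_j$ and $M(|x|^2-(j+1)^2)$. Outside this ball, let $\Psi'$ equal the second function. For large $M$, the function $\Psi'$ is smooth and psh, equals $\Psi_j$ on $\{|x|\le j\}$, and satisfies $\|(J\xi)e^{-\Psi'}\|_p\le C\|\xi\|$. Write $\Psi'=M(|x|^2+h)-M(j+1)^2$, and absorb the constant by rescaling $J$ and $R$.
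\end{proof}

\subsection{Proof of Theorem \ref{T:smooth}}

It suffices to treat one sequence $(E_k)$ that is dense, in the Banach--Mazur distance, among the finite-dimensional subspaces of $\ell^p$, and in which each term is repeated infinitely often. Any other $\ell^p$-sum as in the theorem is isomorphic to a subsum of this one.

\emph{The domain.} Let $M_k,h_k,J_k,R_k$ be given by Lemma \ref{L:finite} for $E_k$. Choose balls $D_k\supset\operatorname{supp}h_k$ as in that lemma, so large that
\begin{equation}\label{E:gauss}
\|(J_k\xi)\,e^{-M_k|x|^2/2}\|_{L^p(\C^2\setminus D_k)}\le2^{-k}\|\xi\|.
\end{equation}
Put $a_k=2^{-k-1}$ and $x_k=(a_k,0)$. Choose $\epsilon_k>0$ so small that
\[
U_k:=x_k+\epsilon_kD_k\subset\{|x-x_k|<a_k/20\},\qquad\epsilon_k^2\|h_k\|_\infty\le a_k^2/100 .
\]
For integers $n_1<n_2<\cdots$, set
\[
\beta_k=n_k+\frac2p,\qquad\lambda_k=\frac{M_k}{\beta_k\epsilon_k^2},\qquad
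\varphi_k(x)=\lambda_k\epsilon_k^2\,h_k\Big(\frac{x-x_k}{\epsilon_k}\Big).
\]
Take $n_k$ so large that $\lambda_k\le a_k^k$, $\lambda_k\le\lambda_{k-1}/2$ if $k>1$, and $\|\varphi_k\|_{C^k}\le2^{-k}$.

There is a convex $\chi\in C^\infty[0,1)$ with slope $\lambda_k$ on $I_k=[(0.9a_k)^2,(1.1a_k)^2]$ and with $\chi'(s)=1/(2-2s)$ for $s\ge\frac12$. To obtain it, interpolate $\chi'$ monotonically between consecutive $I_k$ by a fixed rescaled profile. The bound $\lambda_k\le a_k^k$ makes $\chi'$ flat at $0$. Define
\[
\varphi=\chi(|x|^2)+\sum_k\varphi_k,\qquad\Omega=\{(x,t):\ |x|<1,\ |t|<e^{-\varphi(x)}\}.
\]
The function $\varphi$ is smooth. It is psh, because $|x|^2\in I_k$ on $U_k$ and $|x|^2+h_k$ is psh. Near $|x|=1$ the domain is given by $|t|^2<c(1-|x|^2)$. So $\Omega$ is bounded, pseudoconvex, and smoothly bounded.

\emph{The weights.} Put
\[
A_k(x)=\chi(a_k^2)+2\lambda_ka_k(z-a_k),\qquad x'=\frac{x-x_k}{\epsilon_k},\qquad G_k(x')=\beta_k(\varphi-\Re A_k)(x).
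\]
If $L_k$ is the tangent line to $\chi$ on $I_k$, then
\[
\varphi-\Re A_k=\lambda_k|x-x_k|^2+(\chi-L_k)(|x|^2)+\sum_j\varphi_j .
\]
We claim that
\begin{equation}\label{E:G}
G_k=M_k(|x'|^2+h_k(x'))\ \text{ on }D_k,\qquad G_k\ge\tfrac12M_k|x'|^2\ \text{ outside }D_k.
\end{equation}
The first statement is immediate. For the second, note that $\chi\ge L_k$, so only points of $U_j$ with $j\neq k$ need attention. There $|\varphi_j|\le\lambda_ja_j^2/100$. If $j>k$, then $|x-x_k|\ge0.95a_j$ and $\lambda_k\ge\lambda_j$, so $\frac12\lambda_k|x-x_k|^2\ge|\varphi_j|$. If $j<k$, then $\chi-L_k$ has slope at least $\lambda_j/2$ on $I_j$. Hence
\[
(\chi-L_k)(|x|^2)\ge\tfrac12\lambda_j(0.95^2-0.9^2)a_j^2\ge|\varphi_j| .
\]
This proves \eqref{E:G}.

\emph{The operators.} For $g$ holomorphic in $x'$, put
\[
\mathcal I_kg(x,t)=c_k\,t^{n_k}e^{\beta_kA_k(x)}g(x').
\]
Integration in $t$ shows that $c_k>0$ can be chosen so that
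\[
\|\mathcal I_kg\|_{L^p(\Omega\cap\{x\in U\})}=\|ge^{-G_k}\|_{L^p((U-x_k)/\epsilon_k)}
\]
for every measurable subset $U$ of the unit ball.

For $\xi=(\xi^k)\in(\bigoplus E_k)_{\ell^p}$, define $J\xi=\sum_k\mathcal I_kJ_k\xi^k$. By \eqref{E:G}, Lemma \ref{L:finite} and \eqref{E:gauss}, the $k$th term has norm at most $C\|\xi^k\|$ over $U_k$ and at most $2^{-k}\|\xi^k\|$ elsewhere. The $U_k$ are disjoint. So the series converges in $A^p(\Omega)$, or pointwise and boundedly if $p=\infty$, and $J$ is bounded.

For $f\in A^p(\Omega)$, write the term of degree $n_k$ in its Taylor series in $t$ as $\mathcal I_kg_k$, and define $Rf=(R_kg_k)_k$. This term is obtained by averaging over rotations of $t$, which is contractive on $L^p(\Omega\cap\{x\in U_k\})$. By \eqref{E:G} and Lemma \ref{L:finite},
\[
\|R_kg_k\|\le C\|f\|_{L^p(\Omega\cap\{x\in U_k\})}.
\]
So $R$ is bounded. Since the $n_k$ are distinct, $RJ=I$. \qed

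\end{document}
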